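\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathbb W}
\newcommand{\SSS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbf X}
\newcommand{\B}{\mathbf B}
\newcommand{\x}{\mathbf x}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The Airy ISDE for all $\beta$ and all initial configurations]{The Airy infinite-dimensional stochastic differential equation for all $\beta$ and all initial configurations}
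\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the infinite-dimensional stochastic differential equation (ISDE) of Osada and Tanemura for the Airy$_\beta$ random point field for every $\beta>0$. A solution starts from a given configuration with a right-most particle if and only if the renormalized sum in the drift converges at that configuration. The set of these configurations is explicit. The solution is strong, never leaves this set, and is pathwise unique without any further constraint.

The solution is the limit of finite Dyson Brownian motions. It is reversible with respect to the Airy$_\beta$ random point field, and in equilibrium it is the Airy$_\beta$ line ensemble. If the initial points are asymptotic to the Airy zeros, it approaches the stationary solution almost surely, uniformly over all particles.
\end{abstract}
\maketitle
\tableofcontents

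\section{Introduction}\label{s:1}

Let $\beta>0$. Seen from its right edge, the Gaussian $\beta$-ensemble of size $N$ is the law $\mu_\beta^N$ on $\{x_1>\dots>x_N\}$ with density proportional to
\begin{equation}\label{:11}
\prod_{i<j}|x_i-x_j|^\beta\exp\Big(-\beta\sum_{k=1}^N\Big(N^{1/3}x_k+\frac{x_k^2}{4N^{1/3}}\Big)\Big).
\end{equation}
For $\beta=1,2,4$ it describes the largest eigenvalues of Gaussian random matrices. Ram\'irez, Rider and Vir\'ag \cite{RRV} proved that, for every $\beta>0$ and every $k$, the law of $(x_1,\dots,x_k)$ converges as $N\to\infty$. The limits define a law $\mu_\beta$ on decreasing sequences tending to $-\infty$, called the Airy$_\beta$ random point field.

The measure $\mu_\beta^N$ is reversible for the gradient diffusion
\begin{equation}\label{:12}
dX_i^N=dB_i+\frac\beta2\Big(\sum_{k\ne i}\frac1{X_i^N-X_k^N}-N^{1/3}-\frac{X_i^N}{2N^{1/3}}\Big)dt .
\end{equation}
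Osada and Tanemura \cite{OT} identified the limit of \eqref{:12} as the ISDE
\begin{equation}\label{:A}\tag{\textsf{Airy}}
dX_i=dB_i+\frac\beta2\,b_i(\X)\,dt,\qquad
b_i(\x)=\lim_{r\to\infty}\Big(\sum_{k\ne i,\ |x_k|<r}\frac1{x_i-x_k}-\frac{2\sqrt r}{\pi}\Big).
\end{equation}
For $\beta=1,2,4$ they constructed strong solutions from $\mu_\beta$-almost every configuration \cite[Theorems 2.2--2.4]{OT}. They proved uniqueness under four constraints, named (AC), (SIN), (IFC) and (MF). The first requires the law at each positive time to be absolutely continuous with respect to $\mu_\beta$ or to one of its tail components. They left open whether other solutions exist \cite[Section 4.3]{OT}.

Several results are known for other $\beta$. Landon \cite{L} constructed the stationary limit of \eqref{:12} for $\beta\ge1$ and obtained a time-integrated form of the equation. Gorin, Xu and Zhang \cite{GXZ} constructed this limit, the Airy$_\beta$ line ensemble, for all $\beta>0$. Huang and Zhang \cite{HZ} characterized it through its Stieltjes transform. Most recently, S.~Osada \cite{SO} constructed weak solutions of \eqref{:A} for all $\beta>0$ from quasi-every configuration. None of these works gives strong existence and pathwise uniqueness for \eqref{:A} when $\beta\notin\{1,2,4\}$.

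For prescribed initial points, Katori and Tanemura \cite{KT} constructed determinantal edge dynamics at $\beta=2$. In the bulk, Tsai \cite{T} solved the corresponding ISDE for $\beta\ge1$ in a class of regular paths, and Assiotis and Li \cite{AL} extended his approximation theory. They ask for explicit classes of deterministic initial configurations at the edge, and whether finite approximations require additional data at infinity \cite[Section 1.4]{AL}. Uniqueness without constraints cannot be taken for granted, since a related ISDE with logarithmic interaction has several solutions with the same initial condition \cite{AM}.

The purpose of this paper is to settle the initial value problem for \eqref{:A}. In Theorem \ref{t:1} we show, for every $\beta>0$, that a solution exists exactly when the renormalized sum converges at time zero, and that this solution is strong and unique. In Theorem \ref{t:2} we identify the limits of finite systems. Theorems \ref{t:3} and \ref{t:4} concern equilibrium and relaxation.

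We outline the proof. Put $u_k=(1+X_1-X_k)^{-1}$, $V_p=\sum_ku_k^p$ and $\sigma^2=2/\beta$. After a linear time change, It\^o's formula gives
\begin{equation}\label{:13}
dV_2=dM+\big\{V_2^2-2R_1V_3+2V_3+(6\sigma^2-3)V_4-6\sigma^2\big\}dt,
\end{equation}
where $M$ is a local martingale and $R_1=\sum_{k\ge2}u_k^2/(1-u_k)$. The counterterm of \eqref{:A} has disappeared. The only singular term, $R_1V_3$, carries a minus sign and increases when the gaps shrink. Every solution has gaps at most those of the limit of finite systems. Hence the singular term can be discarded when the two equations are subtracted, and Gronwall's inequality shows that the gaps agree.

It remains to prove that the renormalized sum converges at time $t$ if and only if it converges at time $0$. Near $-r$ and on the scale $\sqrt r$, the Stieltjes transform follows the complex Burgers equation up to a vanishing error. We run this equation in both directions of time.

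We use several ideas from earlier work. The comparison of gaps and the greatest solution are due to Tsai \cite{T}. The role of the first two reciprocal power sums as data at infinity is explained in \cite{AL}. The stochastic Burgers equation and its characteristics are used as in \cite{HL,HZ}. The equilibrium estimate follows the moment method of Bourgade, Mody and Pain \cite{BMP}.

Section \ref{s:2} states the results. Section \ref{s:3} develops the finite particle approximation of general one-sided systems, and Section \ref{s:4} deduces the main theorems. Section \ref{s:5} (Appendix 1) contains deterministic estimates, and Section \ref{s:6} (Appendix 2) contains the estimates for \eqref{:11}.

\section{Main results}\label{s:2}

Let $\W$ be the set of sequences $x_1\ge x_2\ge\cdots$ tending to $-\infty$. Put $a_j=-(3\pi j/2)^{2/3}$ and
\[
\SSS=\Big\{\x\in\W\,;\ x_j-a_j=o(j^{1/3})\ \text{ and }\ \sum_{j=1}^\infty\frac{x_j-a_j}{j^{4/3}}\ \text{ converges}\Big\}.
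\]
The series may converge only conditionally, and multiple points are allowed. By Lemma \ref{l:51}, a configuration with distinct points belongs to $\SSS$ if and only if the limits $b_i(\x)$ exist.

\begin{definition}\label{d:1}
A weak solution of \eqref{:A} starting at $\x\in\W$ is a pair $(\X,\B)$ of adapted processes with continuous coordinates on a filtered probability space. The $B_i$ are independent standard Brownian motions for the filtration, and almost surely:
\begin{enumerate}
\item $\X(t)\in\W$ for all $t\ge0$;
\item for a.e.\ $t$ the points $X_i(t)$ are distinct and the limits $b_i(\X(t))$ exist;
\item $b_i(\X)\in L^1_{\rm loc}[0,\infty)$ and $X_i(t)=x_i+B_i(t)+\frac\beta2\int_0^tb_i(\X)\,ds$ for all $i,t$.
\end{enumerate}
The solution is strong if $\X$ is adapted to the completed filtration of $\B$.
\end{definition}

\begin{theorem}\label{t:1}
Let $\beta>0$ and $\x\in\W$.
\begin{enumerate}
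\item A weak solution of \eqref{:A} starting at $\x$ exists if and only if $\x\in\SSS$.
\item There is a Borel map $(\x,\B)\mapsto F_\x(\B)$ such that, for every $\x\in\SSS$, $F_\x(\B)$ is a strong solution starting at $\x$. Every weak solution $(\X,\B)$ starting at $\x$ satisfies $\X=F_\x(\B)$ almost surely.
\item Almost surely $\X(t)\in\SSS$ for all $t\ge0$. The solutions form a strong Markov family on $\SSS$.
\item If $\beta\ge1$, then almost surely $X_i(t)>X_{i+1}(t)$ for all $i$ and all $t>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The weak solutions considered in \cite{OT} are ordered and satisfy Definition \ref{d:1}. Thus the four constraints of \cite{OT} can be removed, and for $\beta=1,2,4$ the solution constructed there is $F_\x(\B)$. For $\beta<1$ particles may collide, and the order fixes the labels after a collision. Other labelings give the same unlabeled process; see Proposition \ref{p:41}.
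\end{remark}

We next consider finite systems. For a finite or infinite configuration, set
\[
z_k=x_1-x_k,\qquad u_k=\frac1{1+z_k},\qquad V_p=\sum_ku_k^p,\qquad
h_r=\sum_{z_k\le r}u_k-\frac{2\sqrt r}\pi .
\]
On $\SSS$ the limit $h=\lim_{r\to\infty}h_r$ exists (Lemma \ref{l:51}). On the set of finite or infinite configurations with $V_2<\infty$ we use the metric
\[
\mathsf d(\x,\mathbf y)=|x_1-y_1|+\sum_k|u_k(\x)^2-u_k(\mathbf y)^2|,
\]
where $u_k=0$ for a missing particle. We write $\x^{[N]}=(x_1,\dots,x_N)$.

For $\lambda\in\R$ and $\gamma\ge0$, consider
\begin{equation}\label{:21}
dX_i^N=dB_i+\frac\beta2\Big(\sum_{k\le N,\,k\ne i}\frac1{X_i^N-X_k^N}-\lambda-\gamma X_i^N\Big)dt,\qquad i\le N.
\end{equation}
By C\'epa and L\'epingle \cite{CL}, for every $\beta>0$ and every nonincreasing initial point, \eqref{:21} has a unique ordered strong solution, and $|X_i^N-X_k^N|^{-1}$ is locally integrable in time. Let $\hat\X^N$ be the solution with $\lambda=\gamma=0$ starting at $\x^{[N]}$. If $\beta\ge1$, it has no collisions at positive times \cite[Proposition 4.3.5]{AGZ}.

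\begin{theorem}\label{t:2}
Let $\beta>0$, $\x\in\SSS$ and $\X=F_\x(\B)$. Let $\X^N$ solve \eqref{:21} with parameters $(\lambda_N,\gamma_N)$ and initial point $\x^N$. Suppose that, for some $c,\theta\in\R$,
\[
\mathsf d(\x^N,\x)\to0,\qquad V_1(\x^N)-\lambda_N\to h(\x)+c,\qquad\gamma_N\to0,\qquad\gamma_N\lambda_N\to\theta .
\]
Then for each $i$, locally uniformly in $t$ and in probability,
\[
X_i^N(t)\to X_i(t)+\frac{\beta c}2\,t+\frac{(2\theta-1)\beta^2}{16}\,t^2 .
\]
In particular, in the same sense,
\begin{equation}\label{:22}
X_i(t)=\lim_{N\to\infty}\Big\{\hat X_i^N(t)-\frac\beta2\Big(\frac{12N}{\pi^2}\Big)^{1/3}t+\frac{\beta^2t^2}{16}\Big\}.
\end{equation}
\end{theorem}

\begin{theorem}\label{t:3}
Let $\beta>0$. Then $\mu_\beta(\SSS)=1$, and $\mu_\beta$ is reversible for \eqref{:A}. Let $\X^*$ be the solution with initial law $\mu_\beta$. For each $k$, the first $k$ coordinates of the stationary solution of \eqref{:12} converge in law in $C([0,\infty);\R^k)$ to those of $\X^*$.
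\end{theorem}

The existence of this limit is known \cite{L,GXZ,HZ}. By its definition in \cite{HZ}, the process $\X^*(2t/\beta)$ is therefore the Airy$_\beta$ line ensemble. Theorem \ref{t:3} shows that this ensemble is the unique strong solution of the ISDE with initial law $\mu_\beta$.

\begin{theorem}\label{t:4}
Let $\beta>0$, and let $\x\in\W$ satisfy $x_j-a_j\to0$. Drive $\X=F_\x(\B)$ and $\X^*$ by the same $\B$, with $\X^*(0)$ independent of $\B$. Then
\[
\lim_{t\to\infty}\ \sup_{j\ge1}|X_j(t)-X_j^*(t)|=0\qquad\text{almost surely.}
\]
\end{theorem}

\begin{remark}
Relaxation was proved in \cite{KT} for $\beta=2$ from the Airy zeros, and in \cite{HZ} for the Stieltjes transform dynamics under a power-law assumption on the initial data. Theorem \ref{t:4} needs no rate. Some centering is necessary, because \eqref{:A} is translation invariant and all translates of $\mu_\beta$ are reversible. We do not determine the long-time behavior from a general point of $\SSS$, nor do we classify all invariant measures.
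\end{remark}

\section{Finite particle approximation of one-sided systems}\label{s:3}

From now on we replace $t$ by $2t/\beta$. In \eqref{:A} and \eqref{:21} this removes the factor $\beta/2$ and replaces $dB_i$ by $\sigma\,dB_i$, where $\sigma^2=2/\beta$.

For a configuration with distinct points and $V_2<\infty$, put
\[
v_i=\sum_k\Big(\frac{\one_{k\ne i}}{x_i-x_k}-u_k\Big),\qquad
R_i=\sum_{k>i}\frac{u_k}{z_k-z_i},\qquad q=v_1=R_1-1 .
\]
Since $(z_k-z_i)^{-1}-u_k=(1+z_i)u_k/(z_k-z_i)$, these series converge absolutely, and
\begin{equation}\label{:31}
\sum_{i\le j}v_i\ge R_j-j^2,\qquad |v_j|\le j+(1+z_j)\sum_{i\le j}R_i .
\end{equation}
On $\SSS$ we have $b_i=v_i+h$ by Lemma \ref{l:51}. We first allow an arbitrary common drift:
\begin{equation}\label{:D}
dX_i=\sigma\,dB_i+\big(v_i(\X)+H\big)dt,\qquad i\in\mathbb N .
\end{equation}
Here the progressively measurable process $H$ is part of the solution. Definition \ref{d:1} applies with $v_i+H$ in place of $b_i$, and condition (2) now requires $V_2<\infty$ for a.e.\ $t$. We write $Z_i=X_1-X_i$ and $G_i=X_i-X_{i+1}$.

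\begin{theorem}\label{t:31}
Let $\x\in\W$. Equation \eqref{:D} has a solution starting at $\x$ if and only if $V_2(\x)<\infty$. Every solution satisfies $Z_j=\lim_{K\to\infty}\hat Z_j^K$ for all $j$, almost surely.
\end{theorem}

By a \emph{system} we mean either a solution of \eqref{:21} with $\gamma\le1$, or a solution of \eqref{:D}, in which case $\gamma=0$. The initial point is deterministic. In both cases
\begin{equation}\label{:32}
dZ_j=\sigma\,d(B_1-B_j)+(q-v_j-\gamma Z_j)\,dt .
\end{equation}

\subsection{Comparison of gaps}

\begin{lemma}\label{l:31}
Let $\X$ be a system with at least $K$ particles. Let $\hat\X$ be a $K$-particle system with $\lambda=\gamma=0$, driven by the same $\B$. Then $\sum_{i<K}(G_i-\hat G_i)_+$ is nonincreasing in time.
\end{lemma}

\begin{proof}
The differences $U_i=X_i-\hat X_i$, $i\le K$, are absolutely continuous. For a.e.\ $t$,
\begin{equation}\label{:33}
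\dot U_i=\sum_{k\le K,\,k\ne i}c_{ik}(U_k-U_i)+f_i,\qquad
c_{ik}=\frac1{(X_i-X_k)(\hat X_i-\hat X_k)}>0 .
\end{equation}
Here $f_1\le\dots\le f_K$, because the confining force and the force exerted by each particle $k>K$ are decreasing functions of $X_i$.

Put $\xi_l=U_{l+1}-U_l=\hat G_l-G_l$. The sum in \eqref{:33} equals $\sum_{l<K}A_{il}\xi_l$, where $A_{il}=\sum_{l<k\le K}c_{ik}$ for $l\ge i$ and $A_{il}=-\sum_{k\le l}c_{ik}$ for $l<i$. Thus $\dot\xi_i\ge\sum_lQ_{il}\xi_l$ with $Q_{il}=A_{i+1,l}-A_{il}$. Since $c_{ik}$ decreases as $i$ moves away from $k$, we have $Q_{il}\ge0$ for $l\ne i$. Also $\sum_{i<K}Q_{il}=A_{Kl}-A_{1l}\le0$. With $I=\{i\,;\,\xi_i<0\}$ we obtain, for a.e.\ $t$,
\[
\frac d{dt}\sum_{i<K}(-\xi_i)_+=-\sum_{i\in I}\dot\xi_i\le\sum_{l\in I}|\xi_l|\sum_{i\in I}Q_{il}\le0 .\qedhere
\]
\end{proof}

\subsection{Estimates of power sums}

\begin{lemma}\label{l:32}
For every solution of \eqref{:D}, the functions $V_2$, $H$, $v_j$ and $R_j$ are almost surely locally integrable in time.
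\end{lemma}

\begin{proof}
Fix a sample path and $T$. By Dini's theorem there is $n$ with $Z_n\ge2$ on $[0,T]$. The functions $g_i=v_i+H$ are integrable on $[0,T]$, and
\[
\sum_{i<j\le n}(Z_j-Z_i)(g_i-g_j)=\frac{n^2(n-1)}2-\sum_{i<j\le n<k}\frac{(Z_j-Z_i)^2}{(Z_k-Z_i)(Z_k-Z_j)} .
\]
The terms with $(i,j)=(1,n)$ sum to at least $4\sum_{k>n}Z_k^{-2}$. Hence $V_2$ is integrable.

Put $\psi_i=(1-Z_i)_+$, which vanishes for $i\ge n$. Then
\[
\sum_i\psi_iv_i=\sum_{i<k\le n}\frac{\psi_i-\psi_k}{Z_k-Z_i}-\sum_{i,k\le n}\psi_iu_k+\sum_{i<n<k}\psi_i\frac{(1+Z_i)u_k}{Z_k-Z_i},
\]
which is at most $2n^2+6nV_2$ in absolute value. Since $\sum_i\psi_i\ge1$ and $\sum_i\psi_ig_i$ is integrable, $H$ is integrable. So is each $v_j$, and then each $R_j$ by \eqref{:31}.
\end{proof}

For $\ell\ge1$, put $u_{k,\ell}=(\ell+z_k)^{-1}$ and $V_{p,\ell}=\sum_ku_{k,\ell}^p$. Let $q_\ell=\sum_k(\one_{k\ge2}/z_k-u_{k,\ell})$. Then $q_\ell\ge-1/\ell$ and $V_{2,\ell}\le V_2\le\ell^2V_{2,\ell}$. If $V_2<\infty$, then $V_{2,\ell}\downarrow0$ as $\ell\to\infty$.

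\begin{lemma}\label{l:33}
For every system, almost surely, $V_2=\sum_ku_k^2$ converges locally uniformly on $[0,\infty)$. For each $\ell\ge1$,
\begin{equation}\label{:34}
\begin{split}
dV_{2,\ell}=dM+\big\{V_{2,\ell}^2-2q_\ell V_{3,\ell}&+(6\sigma^2-3)V_{4,\ell}-6\sigma^2\ell^{-4}\\
&+2\gamma(V_{2,\ell}-\ell V_{3,\ell})\big\}dt,
\end{split}
\end{equation}
where $dM=-2\sigma\sum_ju_{j,\ell}^3\,d(B_1-B_j)$. Moreover, with $C$ depending only on $\sigma$,
\begin{equation}\label{:35}
\mathbb P\Big(\sup_{t\le T}V_{2,\ell}\ge1\Big)\le e^{CT}V_{2,\ell}(0).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $\ell$. Note that $(Z_k-Z_j)^{-1}-u_k=u_k^2/(u_j-u_k)$. It\^o's formula and \eqref{:32} give
\begin{equation}\label{:36}
\begin{split}
du_j=-\sigma u_j^2\,d(B_1-B_j)+\Big\{&-qu_j^2-u_j^3+2\sigma^2\one_{j\ge2}u_j^3\\
&+\sum_{k\ne j}\frac{u_j^2u_k^2}{u_j-u_k}+\gamma(u_j-\ell u_j^2)\Big\}dt .
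\end{split}
\end{equation}
For $j=1$ both sides vanish. For a finite system, \eqref{:34} follows by symmetrizing the double sum. Let the system be infinite.

\emph{Step 1: $V_2$ is locally bounded.} Take $\ell=1$ and put $S_n=\sum_{j\le n}u_j^2\ge1$. In the drift of $S_n$, a pair $j<k\le n$ contributes $2u_j^2u_k^2$, and a pair $j\le n<k$ contributes $2u_j^3u_k^2/(u_j-u_k)$. Both are positive, so the drift is at least $-2(|q|+1)S_n$. The bracket of $S_n$ has density at most $8\sigma^2S_n^2$. Hence
\[
d\log S_n\ge dL_n-(2|q|+2+4\sigma^2)\,dt,
\]
where $L_n$ is a martingale with $d\langle L_n\rangle\le8\sigma^2dt$. Integrate from $s\le T$ to $t\in[T,T+1]$, and average over $t$. This gives
\[
\sup_{s\le T}\log S_n(s)\le\int_T^{T+1}V_2\,dt+\int_0^{T+1}(2|q|+2+4\sigma^2)\,dt+2\sup_{t\le T+1}|L_n(t)| .
\]
The integrals are finite by Lemma \ref{l:32}. The last term has a finite lower limit by Doob's inequality and Fatou's lemma. The left side increases with $n$, so $\sup_{s\le T}V_2(s)<\infty$ almost surely.

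\emph{Step 2: the equation.} Choose $\varphi_\eps\in C^2[0,1]$ vanishing near $0$, with $0\le\varphi_\eps''\le2$ and $\varphi_\eps''=2$ on $[\eps,1]$. On a bounded time interval only finitely many $\varphi_\eps(u_j)$ are nonzero. By \eqref{:36}, the drift of $\sum_j\varphi_\eps(u_j)$ is
\begin{multline*}
-\sum_j\varphi_\eps'(u_j)(qu_j^2+u_j^3)+\sigma^2\sum_{j\ge2}\big(2\varphi_\eps'(u_j)u_j^3+\varphi_\eps''(u_j)u_j^4\big)\\
+\sum_{j<k}u_j^2u_k^2\,\frac{\varphi_\eps'(u_j)-\varphi_\eps'(u_k)}{u_j-u_k}.
\end{multline*}
The sum of the absolute values of these terms is dominated, term by term, by $C(1+|q|+V_2)V_2$. This is integrable by Step 1. As $\eps\to0$, dominated convergence for ordinary and stochastic integrals gives \eqref{:34} for all $t$. In particular $V_2$ is continuous, and the series converges locally uniformly by Dini's theorem.

Finally, the drift in \eqref{:34} is at most $CV_{2,\ell}$ while $V_{2,\ell}\le1$. Thus $e^{-Ct}V_{2,\ell}$, stopped when $V_{2,\ell}$ reaches $1$, is a nonnegative supermartingale. This proves \eqref{:35}.
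\end{proof}

By \eqref{:35}, the variables $\sup_{t\le T}V_2$ are tight along any sequence of systems whose initial points converge in $\mathsf d$.

\begin{lemma}\label{l:34}
Let $\x\in\W$ with $V_2(\x)<\infty$. Almost surely $\hat Z_j^K$ decreases locally uniformly to a process $Z_j$, and \eqref{:32} holds with $\gamma=0$. For every locally integrable progressive $H$, a solution of \eqref{:D} is given by
\begin{equation}\label{:37}
X_j(t)=x_1+\sigma B_1(t)+\int_0^t(q+H)\,ds-Z_j(t).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:31}, each gap $\hat G_i^K$ is nonincreasing in $K$. Therefore $\hat Z_j^K$ decreases to a limit $Z_j$, and the corresponding $V_2^K$ and $R_j^K$ increase to $V_2$ and $R_j$. By tightness, $\sup_{t\le T}V_2<\infty$ almost surely. In particular $Z_j(t)\to\infty$ as $j\to\infty$, for all $t$.

Since $V_3^K\ge1$, \eqref{:34} with $\ell=1$ gives
\[
2\int_0^TR_1^K\,dt\le V_2(\x)+M^K(T)+\int_0^T\big((V_2^K)^2+CV_2^K\big)dt .
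\]
The right side is tight, so $\int_0^TR_1\,dt<\infty$ almost surely. Summing \eqref{:32} over the first $j$ indices and using \eqref{:31}, we get
\[
\int_0^TR_j^K\,dt\le j^2T+j\int_0^TR_1\,dt+\sum_{i\le j}\big(z_i+\sigma B_1(T)-\sigma B_i(T)\big).
\]
Thus every $R_j$ is integrable, and the limiting points are distinct for a.e.\ $t$. At such times $v_j^K\to v_j$. By \eqref{:31}, $|v_j^K|\le j+(1+\hat Z_j^j)\sum_{i\le j}R_i$, so the convergence holds in $L^1[0,T]$. We can now pass to the limit in \eqref{:32}, uniformly on $[0,T]$.
\end{proof}

\subsection{Key estimate}

In the rest of this section, $\x\in\W$ satisfies $V_2(\x)<\infty$, and $Z$ is the process of Lemma \ref{l:34}. Quantities without a superscript refer to $Z$.

\begin{proposition}\label{p:31}
Let $\X^n$ be systems driven by $\B$, with $\gamma_n\to0$ and $\mathsf d(\X^n(0),\x)\to0$. Put $\Delta_n=\sum_k|(u_k^n)^2-u_k^2|$. Then, for every $T$,
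\[
\sup_{t\le T}\Delta_n+\int_0^T|q^n-q|\,dt\to0\qquad\text{in probability.}
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:31}, for $j\le K$ and large $n$,
\[
Z_j^n(t)\le\hat Z_j^K(t)+\sum_{i<K}\big(G_i^n(0)-G_i(0)\big)_+ .
\]
Letting $n\to\infty$ and then $K\to\infty$, we see that $\sup_{t\le T}(Z_j^n-Z_j)_+\to0$ almost surely.

Let $\Psi=R_1V_3$ and $\Psi^n=R_1^nV_3^n$. Put
\[
\eps_n(t)=\sum_k\big(u_k^2-(u_k^n)^2\big)_+,\qquad\rho_n(t)=\int_0^t(\Psi-\Psi^n)_+\,ds .
\]
Then $\eps_n\to0$ uniformly on $[0,T]$, because $\sum_ku_k^2$ converges uniformly. Both $R_1$ and $V_3$ are sums of decreasing functions of the $Z_k$. Fatou's lemma gives $\liminf_n\Psi^n\ge\Psi$, and so $\rho_n(T)\to0$ by dominated convergence.

Let $\tau_n$ be the minimum of $T$ and the first time at which $V_2+V_2^n+\int_0^t\Psi\,ds\ge L$. By tightness, $\limsup_n\mathbb P(\tau_n<T)\to0$ as $L\to\infty$. We have
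\[
\Delta_n=V_2^n-V_2+2\eps_n,\qquad |V_p^n-V_p|\le\tfrac p2\Delta_n\quad(p=2,3,4).
\]
Subtract the two equations \eqref{:34} with $\ell=1$. For $t\le\tau_n$ this gives
\begin{equation}\label{:38}
\Delta_n(t)+2\int_0^t|\Psi^n-\Psi|\,ds\le e_n+C_L\int_0^t\Delta_n\,ds+M^n(t)-M(t),
\end{equation}
where $e_n=\Delta_n(0)+2\sup_{t\le\tau_n}\eps_n(t)+4\rho_n(\tau_n)+2\gamma_nLT$. The variables $e_n$ are bounded and tend to zero. Also $d\langle M^n-M\rangle\le C\Delta_n^2\,dt$, and $\Delta_n\le L$ up to $\tau_n$.

Taking expectations and using Gronwall's inequality, we obtain $\sup_{t\le T}\E\Delta_n(t\wedge\tau_n)\to0$. Hence $\E\langle M^n-M\rangle_{\tau_n}\to0$. The right side of \eqref{:38} therefore tends to zero in probability, uniformly on $[0,\tau_n]$. Finally, $q^n+1=\Psi^n/V_3^n$ and $V_3^n\ge1$, which gives the convergence of $q^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:31}]
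Lemma \ref{l:33} shows that $V_2(\x)<\infty$ is necessary, and Lemma \ref{l:34} that it is sufficient. For uniqueness, apply Proposition \ref{p:31} to the constant sequence $\X^n=\X$.
\end{proof}

We next recover the position of the first particle. Define
\[
\Pi(t)=-\sigma\sum_j\int_0^tu_j^2\,d(B_1-B_j)+\int_0^t\big\{-qV_2+(2\sigma^2-1)V_3-2\sigma^2\big\}ds .
\]

\begin{proposition}\label{p:32}
Let $\X^N$ be finite systems with $\mathsf d(\X^N(0),\x)\to0$, $\gamma_N\to0$ and $\gamma_N\lambda_N\to\theta$. Put $P^N=V_1^N-\lambda_N$, and suppose that $P^N(0)\to P_0$. Then $P^N\to H:=P_0+\Pi+\theta t$, and $\X^N$ converges in $\mathsf d$ to the process \eqref{:37}. Both limits hold locally uniformly in time, in probability.
\end{proposition}

\begin{proof}
Sum \eqref{:36} with $\ell=1$ over $j\le N$. The double sum cancels by antisymmetry. With $\Pi^N$ defined like $\Pi$, we obtain
\begin{align*}
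dP^N&=d\Pi^N+\gamma_N(P^N+\lambda_N-V_2^N)\,dt,\\
dX_1^N&=\sigma\,dB_1+(q^N+P^N-\gamma_NX_1^N)\,dt .
\end{align*}
Proposition \ref{p:31} gives $\Pi^N\to\Pi$, and $q^N\to q$ in $L^1_{\rm loc}$. The claim follows from these two linear equations.
\end{proof}

\subsection{Conservation of the renormalized sum}

Let $\HH$ be the upper half-plane. We write $\eta=\Im w$ for $w\in\HH$. To a configuration with $V_2<\infty$ and a number $P\in\R$ we attach
\begin{equation}\label{:39}
m(w)=\sum_k\Big(\frac1{x_k-w}+u_k\Big)-P,\quad
\Theta(w)=\sum_k\big(\eta u_k-\arg(w-x_k)\big)-\eta P .
\end{equation}
The summands are $O(u_k^2)$, locally uniformly in $w$ and $x_1$. Hence $m$ and $\Theta$ depend continuously on $(\x,P)$. The function $m$ maps $\HH$ into $\HH$, and $\Theta$ is the imaginary part of a primitive of $m$. Put
\[
D(r)=\#\{k\,;\,z_k\le r\}-\frac{2}{3\pi}r^{3/2}.
\]
Membership in $\SSS$, and the values of $h$ and $D$, depend only on the distances $z_k$.

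\begin{proposition}\label{p:33}
Let $\mathbf Y$ be the process \eqref{:37} with $H=\Pi$. Almost surely, the following holds. If $\mathbf Y(t_0)\in\SSS$ for some $t_0\ge0$, then $\mathbf Y(t)\in\SSS$ for all $t\ge0$, and
\[
h(\mathbf Y(t))=h(\x)+\Pi(t)+t/2 .
\]
\end{proposition}

\begin{proof}
Let $m_t$ and $\Theta_t$ be attached to $(\mathbf Y(t),\Pi(t))$. Put $\kappa=(\sigma^2-1)/2$ and
\[
I_t(w)=\Theta_t(w)-\Theta_0(w)-\int_0^t\Im\big(\tfrac12m_s(w)^2+\kappa\,m_s'(w)\big)ds .
\]
This field is jointly continuous, and harmonic in $w$.

\emph{Step 1: $I_t(w)$ is a local martingale.} Consider a finite system with $\gamma=0$ and $P=V_1-\lambda$. Then $m=\sum_k(X_k-w)^{-1}+\lambda$ and $\Theta=\Im\Lambda$, where $\Lambda=\lambda w-\sum_k\log(w-X_k)$. It\^o's formula gives
\[
d\Lambda=\sigma\sum_k\frac{dB_k}{w-X_k}+\Big(\frac{m^2-\lambda^2}2+\kappa\,m'\Big)dt .
\]
Start this system at $\x^{[N]}$ with $\lambda=V_1(\x^{[N]})$, and apply Proposition \ref{p:32}. For each $w$ we obtain, almost surely,
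\[
I_t(w)=\sigma\Im\sum_k\int_0^t\frac{dB_k}{w-Y_k}.
\]

\emph{Step 2: the Burgers equation at infinity.} Fix $T$, and let
\[
\Omega_\eps=\{w\in\HH\,;\,|w|\ge1,\ \eta\ge\eps|w|^{1/2}\}.
\]
Let $\tau$ be the first time at which $V_2+|Y_1|\ge L$. By Doob's inequality and Lemma \ref{l:52}\,(1), $\E\sup_{t\le T\wedge\tau}I_t(w)^2\le C|w|^2/\eta^2$ for $|w|\ge1$. The function $|w|^{-1}\eta^{-2}$ is integrable over $\Omega_\eps$ with respect to area. Letting $L\to\infty$, we find that almost surely, for all $T$ and $\eps$,
\[
\int_{\Omega_\eps}|w|^{-3}\sup_{t\le T}I_t(w)^2\,dA(w)<\infty .
\]
For large $w\in\Omega_\eps$, the disc with center $w$ and radius $\eta/2$ lies in $\Omega_{\eps/3}$. The interior estimates for harmonic functions on this disc give
\[
|I_t(w)|+\eta|\nabla I_t(w)|=o(|w|^{3/2}/\eta).
\]
Here and below, $w\to\infty$ in $\Omega_\eps$, and the estimates are uniform in $t\le T$.

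By Lemma \ref{l:33}, $\sup_{t\le T}V_{2,\ell}\to0$ as $\ell\to\infty$. Lemma \ref{l:52}\,(1) then gives $|m_t'|+\eta|m_t''|=o(|w|^2/\eta^2)$, which is $o(|w|^{3/2}/\eta)$ on $\Omega_\eps$. Since $|\nabla I_t|=|m_t-m_0-\int_0^t(m_sm_s'+\kappa m_s'')ds|$, we conclude that
\begin{align}
\Theta_t(w)-\Theta_0(w)-\frac12\int_0^t\Im\big(m_s(w)^2\big)ds&=o(|w|^{3/2}/\eta),\label{:310}\\
m_t(w)-m_0(w)-\int_0^tm_s(w)m_s'(w)\,ds&=o(|w|^{3/2}/\eta^2).\label{:311}
\end{align}
The rest of the proof is deterministic. Suppose that $\mathbf Y(t_0)\in\SSS$, and take $T\ge t_0$.

\emph{Step 3: the counting function.} Put $F_t^r(\zeta)=r^{-1/2}m_t(-r+\zeta\sqrt r)$ for $\zeta\in\HH$. By Lemmas \ref{l:51} and \ref{l:52}\,(3), $F^r_{t_0}\to\ii$ locally uniformly as $r\to\infty$. By \eqref{:311}, Lemma \ref{l:53} applies. Hence $F^r\to\ii$ locally uniformly on $[0,T]\times\HH$.

Take $w=-r+\ii\eps\sqrt r$. Then $\Im(m_s(w)^2)=o(r)$, and \eqref{:310} gives $\Theta_t(w)-\Theta_0(w)=o(r)$. Let $n_t(r)=\#\{k\,;\,Y_k(t)\ge-r\}$. Lemma \ref{l:52}\,(2) yields
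\[
\limsup_{r\to\infty}\ r^{-1}\sup_{t\le T}|n_t(r)-n_0(r)|\le C\eps .
\]
Now $\eps$ is arbitrary, $Y_1$ is bounded on $[0,T]$, and $D(r)=o(r)$ at time $t_0$. Therefore $D(r)=o(r)$ uniformly in $t\le T$.

\emph{Step 4: the constant.} Lemma \ref{l:52}\,(3) now applies uniformly in $t\le T$. Together with \eqref{:311} at $w=\ii y$, it gives
\[
h_y(\mathbf Y(t))-h_y(\x)-\Pi(t)=m_t(\ii y)-m_0(\ii y)+o(1)=t/2+o(1)
\]
as $y\to\infty$. Taking $t=t_0$ shows that $h_y(\x)$ converges. Hence $h_y(\mathbf Y(t))$ converges to the stated limit for every $t\le T$.
\end{proof}

\section{Proof of the main theorems}\label{s:4}

\subsection{Proof of Theorem \ref{t:1}: unique strong solutions}

Let $\x\in\SSS$, and define $\X$ by \eqref{:37} with
\begin{equation}\label{:41}
H(t)=h(\x)+\Pi(t)+t/2 .
\end{equation}
By Proposition \ref{p:33} with $t_0=0$, we have $\X(t)\in\SSS$ and $H(t)=h(\X(t))$ for all $t$. Since $b_i=v_i+h$, the process $\X$ is a strong solution of \eqref{:A}.

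Conversely, let $(\X,\B)$ be a weak solution starting at any $\x\in\W$. By Lemma \ref{l:51}, $\X(t)\in\SSS$ for a.e.\ $t$, and $\X$ solves \eqref{:D} with $H=h(\X)$. Theorem \ref{t:31} shows that $V_2(\x)<\infty$ and that $X_1-X_j$ is the process $Z_j$ of Lemma \ref{l:34}. Proposition \ref{p:33} then gives $\x\in\SSS$ and \eqref{:41}. Hence $\X$ is the solution constructed above.

The finite systems are Borel functions of $(\x,\B)$. So are their limit $Z$, and the process \eqref{:37} with $H$ given by $h$ evaluated on $Z$. This defines $F_\x(\B)$. By conditioning, uniqueness extends to random initial points. Applying it to the process shifted by a stopping time gives the strong Markov property. This proves (1)--(3).

Let $\beta\ge1$. Fix $n,L\in\mathbb N$ and a rational $s\ge0$. Let $\tau$ be the first time after $s$ at which $G_n^{-1}+Z_n+V_2+|H|\ge L$. On $[s,\tau]$, the first $n$ particles solve \eqref{:21} with $\lambda=\gamma=0$ and an additional bounded adapted drift. Continue them after $\tau$ without this drift. By Girsanov's theorem and the non-collision of the finite system, they do not collide in $(s,\tau]$.

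Suppose that $G_i(t_0)=0$ for some $t_0>0$. There is $n>i$ with $G_n(t_0)>0$. By continuity, $s<t_0<\tau$ for suitable $s$ and $L$. There are countably many triples $(n,L,s)$, so (4) follows. \qed

\smallskip
We also record the statement on labels mentioned in Section \ref{s:2}.

\begin{proposition}\label{p:41}
Let $(\X,\B)$ satisfy Definition \ref{d:1} without the requirement that $\X(t)$ be ordered. Assume instead that $\sup_{t\le T}X_i(t)\to-\infty$ as $i\to\infty$, for each $T$. Then the decreasing rearrangement $\X^\downarrow$ is a weak solution for another Brownian motion. In particular, its law is determined by its initial point.
\end{proposition}

\begin{proof}
On $[0,T]$, finitely many labels occupy each rank. Hence $\X^\downarrow$ is continuous and each $b_k(\X^\downarrow)$ is integrable. The proof of Lemma \ref{l:32} uses only these properties. It shows that $|X_i-X_j|^{-1}$ is locally integrable for $i\ne j$.

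Sort $X_1,\dots,X_n$ by finitely many operations $(f,g)\mapsto(f\vee g,f\wedge g)$. At each operation, $|f-g|^{-1}$ is locally integrable and $d\langle f-g\rangle\le C\,dt$. By the occupation formula, the local time of $f-g$ at zero vanishes. Applying Tanaka's formula and letting $n\to\infty$, we obtain
\[
dX_k^\downarrow=\sum_i\one(X_i\text{ has rank }k)\,dX_i .
\]
By L\'evy's theorem, the processes $\sum_i\int\one(X_i\text{ has rank }k)\,dB_i$ are independent Brownian motions.
\end{proof}

\subsection{Proof of Theorem \ref{t:2}: finite systems}

By Proposition \ref{p:32}, $\X^N$ converges to \eqref{:37} with $H=h(\x)+c+\Pi+\theta t$. By \eqref{:41}, this limit is $\X(t)+ct+(\theta-\frac12)t^2/2$. Returning to the original time gives the first claim. For \eqref{:22}, take $\x^N=\x^{[N]}$, $\gamma_N=0$ and $\lambda_N=(12N/\pi^2)^{1/3}$. Then $c=0$ by Lemma \ref{l:51}. \qed

\subsection{Proof of Theorem \ref{t:3}: equilibrium}

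Lemma \ref{l:61} gives $\mu_\beta(\SSS)=1$. By that lemma and Skorokhod's theorem, we can realize $\x^N\sim\mu_\beta^N$ and $\x\sim\mu_\beta$, independently of $\B$, so that almost surely
\[
\mathsf d(\x^N,\x)\to0,\qquad V_1(\x^N)-N^{1/3}\to h(\x).
\]
Equation \eqref{:12} has $\lambda_N=N^{1/3}$ and $\gamma_N=N^{-1/3}/2$. Conditionally on the initial points, Theorem \ref{t:2} applies with $c=0$ and $\theta=1/2$. Hence $\X^N\to\X^*$. The law of $(\X^N(0),\X^N(t))$ is symmetric, and so is its limit. \qed

\subsection{Proof of Theorem \ref{t:4}: relaxation}

Put $U=\X-\X^*$. By Lemma \ref{l:61}, $U_j(0)\to0$ almost surely. We condition on $\X^*(0)$. Let $\varphi(u)=(|u|-\eps)_+^2$, so that $\mathcal E=\sum_j\varphi(U_j(0))$ is finite.

The difference of the two finite systems in \eqref{:22} satisfies \eqref{:33} with $f_i=0$. Multiply by $\varphi'(U_i)$, sum over $i$, and integrate. By \eqref{:22} and Fatou's lemma,
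\begin{equation}\label{:42}
\sum_j\varphi(U_j(t))+\int_0^t\sum_{i<k}\frac{(U_i-U_k)(\varphi'(U_i)-\varphi'(U_k))}{(X_i-X_k)(X_i^*-X_k^*)}\,ds\le\mathcal E .
\end{equation}
The choice $\eps=\|U(0)\|_\infty$ shows that $\|U(t)\|_\infty\le\|U(0)\|_\infty$. Restart both processes at a fixed time $s$ and use Fubini's theorem. We find that almost surely, for a.e.\ $s$, $\|U(t)\|_\infty\le\|U(s)\|_\infty$ for all $t\ge s$.

Suppose that $\limsup_{t\to\infty}\|U(t)\|_\infty>3\eps$. Then for a.e.\ $s$ there is $i$ with $|U_i(s)|>3\eps$. By \eqref{:42}, at most $K=\lceil\mathcal E/\eps^2\rceil$ indices satisfy $|U_k(s)|\ge2\eps$. Hence $|U_k(s)|<2\eps$ for some $k\in(i,i+K]$. This pair contributes at least
\[
2\eps^2\big(K\Gamma(s)+2\|U(0)\|_\infty\big)^{-2},\qquad\Gamma(s)=\sup_j\big(X_j^*(s)-X_{j+1}^*(s)\big),
\]
to the integrand in \eqref{:42}. The process $\Gamma$ is stationary, and it is finite at each fixed time by Lemma \ref{l:61}. The ergodic theorem gives $\int_0^\infty(1+\Gamma)^{-2}ds=\infty$ almost surely. This contradicts \eqref{:42}. Since $\eps>0$ is arbitrary, the theorem follows. \qed

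\section{Appendix 1: Estimates of Stieltjes transforms}\label{s:5}

\begin{lemma}\label{l:51}
A point $\x\in\W$ belongs to $\SSS$ if and only if $h_r(\x)$ has a finite limit $h(\x)$. In this case
\[
V_2(\x)<\infty,\qquad D(r)=o(r),\qquad V_1(\x^{[N]})-(12N/\pi^2)^{1/3}\to h(\x).
\]
If the points of $\x\in\W$ are distinct, then $b_i(\x)$ exists if and only if $\x\in\SSS$, and $b_i=v_i+h$.
\end{lemma}

\begin{proof}
If $h$ or $b_i$ exists, then $\sum_{z_k\le r}u_k=O(\sqrt r)$. Hence $\#\{k\,;\,z_k\le r\}=O(r^{3/2})$ and $V_2<\infty$. The expression defining $b_i$ then equals $v_i+h_{(r+x_1)-}+o(1)$. Thus $b_i$ exists exactly when $h$ does, and $b_i=v_i+h$.

Put $J(r)=\int_0^rD(s)(1+s)^{-2}ds$. Then
\begin{equation}\label{:51}
h_r+\frac2\pi\arctan\sqrt r=\int_{[0,r]}\frac{dD(s)}{1+s}=\frac{D(r)}{1+r}+J(r).
\end{equation}
If $h$ exists, Kronecker's lemma gives $D(r)=o(r)$. The latter condition is equivalent to $x_j-a_j=o(j^{1/3})$, so we may assume it from now on.

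Put $\hat\lambda_N=(12N/\pi^2)^{1/3}$. If $N$ lies between $\#\{z_k<r\}$ and $\#\{z_k\le r\}$, then $N=\frac2{3\pi}r^{3/2}+o(r)$. Therefore $h_r=V_1(\x^{[N]})-\hat\lambda_N+o(1)$. Finally, $\sum_{j\le N}|a_j|^{-1}-\hat\lambda_N$ converges, and
\[
u_j-|a_j|^{-1}=(x_j-a_j)\,a_j^{-2}+O(j^{-4/3}).
\]
So $h$ exists if and only if $\sum_jj^{-4/3}(x_j-a_j)$ converges.
\end{proof}

Part (2) of the next lemma is Pleijel's inequality \cite{P}.

\begin{lemma}\label{l:52}
Let $V_2(\x)<\infty$, and let $m$ and $\Theta$ be as in \eqref{:39}.
\begin{enumerate}
\item With $\ell=1+|w-x_1|$, we have $\sum_k|w-x_k|^{-2}\le4\eta^{-2}\ell^2V_{2,\ell}$.
\item For an absolute constant $C$, $\big|\Theta(w)+\pi\,\#\{k\,;\,x_k\ge\Re w\}\big|\le C\eta|m(w)|$.
\item If $D(r)=o(r)$, then $h_r=o(\log r)$. Moreover, as $w\to\infty$ in $\HH$ and $y\to\infty$,
\[
m(w)=\sqrt w+h_{|w|}-P+o(|w|/\eta),\qquad m(\ii y)m'(\ii y)\to\tfrac12 .
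\]
These estimates are uniform over families in which $x_1$, $P$ and $V_2$ are bounded and $D(r)=o(r)$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $w'=w-x_1$. For $z\ge0$ we have $|z+w'|\ge\eta(z+|w'|)/(2|w'|)$, and $|w'|/(z+|w'|)\le\ell/(z+\ell)$.

(2) Put $\alpha_k=\arg(w-x_k)$. Then $\eta\Im m=\sum_k\sin^2\alpha_k$, and
\[
\Theta-\eta\Re m+\pi\,\#\{x_k\ge\Re w\}=\sum_k\big(\pi\one_{\alpha_k\ge\pi/2}-\alpha_k+\sin\alpha_k\cos\alpha_k\big).
\]
Each summand is at most $C\sin^2\alpha_k$ in absolute value.

(3) By \eqref{:51}, $h_r=J(r)-1+o(1)$. Hence $h_r=o(\log r)$, and $h_{r'}-h_r\to0$ when $r'/r$ stays in a compact subset of $(0,\infty)$. We use the identity
\[
\frac1\pi\int_0^\infty\Big(\frac1{1+s}-\frac1{s+w}\Big)\sqrt s\,ds=\sqrt w-1 .
\]
Integration by parts gives
\[
m(w+x_1)+P=\sqrt w-1+\int_0^\infty D(s)\Big(\frac1{(1+s)^2}-\frac1{(s+w)^2}\Big)ds .
\]
For $s\ge2|w|$ the bracket is $O(|w|s^{-3})$, so this range contributes $o(1)$. On $[0,2|w|]$ the first term gives $J(2|w|)$. The second gives $o(|w|/\eta)$, since $\int_\R|s+w|^{-2}ds=\pi/\eta$. This proves the expansion. Cauchy's estimate on $|w-\ii y|\le y/2$ then gives $m'(\ii y)=1/(2\sqrt{\ii y})+o(1/y)$. Together with $m(\ii y)=\sqrt{\ii y}+o(\log y)$, this proves the last limit. All the bounds depend only on the quantities listed.
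\end{proof}

\begin{lemma}\label{l:53}
Let $F^r:[0,T]\times\HH\to\HH$ be continuous, and holomorphic in the second variable. Suppose that
\[
E_t^r=F_t^r-F_0^r-\int_0^tF_s^r\,\partial F_s^r\,ds\to0
\]
locally uniformly on $[0,T]\times\HH$ as $r\to\infty$. If $F_{t_0}^r\to\ii$ locally uniformly for some $t_0\in[0,T]$, then $F^r\to\ii$ locally uniformly on $[0,T]\times\HH$.
\end{lemma}

\begin{proof}
Fix $\zeta$ with $\Im\zeta>2T+2$. Let $\mathcal K$ be the closed disc with center $\zeta$ and radius $2T+1$. Solve $\dot\zeta_t=-F_t^r(\zeta_t)$, $\zeta_{t_0}=\zeta$, in both time directions until $\zeta_t$ leaves $\mathcal K$. The function $\tilde F=F^r-E^r$ is $C^1$, and
\[
\frac d{dt}\tilde F_t(\zeta_t)=F^r\partial F^r-F^r\partial\tilde F=(\tilde F+E^r)\,\partial E^r .
\]
Both $E^r$ and $\partial E^r$ tend to zero uniformly on $[0,T]\times\mathcal K$. By Gronwall's inequality, $F_t^r(\zeta_t)\to\ii$ uniformly up to the exit times. For large $r$ the speed is at most $2$, so no exit occurs. Moreover $\zeta_t\to\zeta-\ii(t-t_0)$ uniformly.

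Let $r_n\to\infty$ and $t_n\to t_*$. The maps $F_{t_n}^{r_n}:\HH\to\HH$ form a normal family, with $\infty$ allowed as a limit. Every subsequential limit equals $\ii$ at $\zeta-\ii(t_*-t_0)$, for all $\zeta$ as above. It is therefore identically $\ii$.
\end{proof}

\section{Appendix 2: Estimates of the Gaussian $\beta$-ensemble}\label{s:6}

Sharper rigidity estimates are known \cite{BMP,HZ}. We give a short proof of the form that we need, following the method of \cite{BMP}.

\begin{lemma}\label{l:61}
Let $\x^N\sim\mu_\beta^N$ and $\x\sim\mu_\beta$. Then $x_j-a_j=O(j^{-1/6})$ almost surely, and in particular $\x\in\SSS$. Moreover, with the metric $\mathsf d$ in the first component,
\[
\big(\x^N,\,V_1(\x^N)-N^{1/3}\big)\to(\x,h(\x))\qquad\text{in law.}
\]
\end{lemma}

\begin{proof}
Put $\lambda=N^{1/3}$, $\gamma=N^{-1/3}/2$ and $P^N=V_1(\x^N)-\lambda$. The transform \eqref{:39} of $(\x^N,P^N)$ is $m_N(w)=\sum_k(x_k-w)^{-1}+\lambda$. Fix $w\in\HH$, and put
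\[
\Xi=m_N^2+2\gamma wm_N-w,\qquad A=|m_N+\gamma w|.
\]
Let $\beta g_k$ be the derivative in $x_k$ of the logarithm of \eqref{:11}. Since $\gamma N=\lambda^2/2$ and $\gamma\lambda=1/2$, symmetrization gives $\sum_kg_k/(w-x_k)=(\Xi-m_N')/2$. The density \eqref{:11} is absolutely continuous in each variable on $\R^N$ for every $\beta>0$. Integration by parts with $\Phi=\Xi^{n-1}\bar\Xi^n$ yields
\[
\frac\beta2\,\E\big[(\Xi-m_N')\Phi\big]=-\E\Big[m_N'\Phi+\sum_k\frac{\partial_k\Phi}{w-x_k}\Big].
\]
We have $\sum_k|w-x_k|^{-2}=\Im m_N/\eta\le A/\eta$ and $|\partial_k\Xi|=2A|w-x_k|^{-2}$. Hence
\[
\E|\Xi|^{2n}\le C_n\E\big[|\Xi|^{2n-1}A\eta^{-1}+|\Xi|^{2n-2}A^2\eta^{-2}\big],
\]
and Young's inequality gives $\|\Xi\|_{2n}\le C_n\|A\|_{2n}/\eta$. Since $A^2=|\Xi+w+\gamma^2w^2|$, it follows that
\[
\|\Xi\|_{2n}\le C_n\big(\eta^{-2}+|w+\gamma^2w^2|^{1/2}\eta^{-1}\big).
\]
In particular $m_N(w)$ is bounded in $L^{2n}$, so $\gamma wm_N\to0$ in $L^{2n}$. For $\Re w\le0$ we have $|m_N+\sqrt w|\ge\Im\sqrt w\ge(|w|/2)^{1/2}$. We conclude that
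\begin{equation}\label{:61}
\limsup_{N\to\infty}\|m_N(w)-\sqrt w\|_{2n}\le C_n/\eta\qquad\text{if }\Re w\le0,\ \eta\ge|w|^{-1/2}.
\end{equation}

On the event $\{|x_1|\le y/2,\ x_K\le-y\}$ we have
\[
\sum_{k>K}u_k^2\le8\sum_k\frac1{x_k^2+y^2}=\frac{8\Im m_N(\ii y)}y .
\]
By \eqref{:61}, the upper limit of the expectation of the right side is $O(y^{-1/2})$. Together with the convergence of finitely many coordinates \cite{RRV}, this shows that $V_2(\x)<\infty$ almost surely and that $\x^N\to\x$ in law for $\mathsf d$. The variables $m_N(\ii)$ are tight, so the $P^N$ are tight by \eqref{:39}.

Let $(\x,P)$ be a limit in law of $(\x^N,P^N)$ along a subsequence. By Fatou's lemma, its transform $m$ satisfies the bound in \eqref{:61}. For $r\ge2$, integrate $m$ along the polygonal path through
\[
\ii,\qquad\ii r,\qquad-r+\ii r,\qquad-r+\ii r^{-1/2}.
\]
On this path \eqref{:61} applies, and $\int|dw|/\eta=O(\log r)$. Using Lemma \ref{l:52}\,(2) at the endpoint, we get
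\[
\Big\|\pi\,\#\{k\,;\,x_k\ge-r\}-\tfrac23r^{3/2}+\Theta(\ii)\Big\|_{2n}\le C_n\log r .
\]
Take $n=5$, apply the Borel--Cantelli lemma along $r=\sqrt k$, and interpolate by monotonicity. Almost surely,
\[
\#\{k\,;\,x_k\ge-r\}=\frac2{3\pi}r^{3/2}+O(r^{1/4}).
\]
This gives $x_j-a_j=O(j^{-1/6})$.

Lemma \ref{l:52}\,(3) now gives $m(\ii y)-\sqrt{\ii y}\to h(\x)-P$ almost surely. By \eqref{:61}, the same quantity tends to zero in $L^2$. Hence $P=h(\x)$ for every subsequential limit, which completes the proof.
\end{proof}

\end{document}
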